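# Sharp connectivity thresholds for linkages, dexterous sets and $K_{a,k}$ minors in large graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large $(2k+2)$-connected graph is $k$-linked, as conjectured by Thomassen. More generally, every set of $t$ vertices in a sufficiently large $(t+2)$-connected graph is dexterous. We also prove that every sufficiently large $(2a+1)$-connected graph has a $K_{a,k}$ minor. The connectivity bounds are best possible.

## 1. Introduction

Elbracht, Kneip and Teegen [8] call a vertex set $X$ *$m$-agile* if, for every partition of $X$ into at most $m$ classes, the classes lie in pairwise disjoint connected subgraphs. They call $X$ *dexterous* if it is $m$-agile for every $m$; such sets are also called *knitted*. These notions extend the linkage problem: a graph is *$k$-linked* if any $k$ disjoint pairs of vertices can be joined by disjoint paths. The basic graph with a large $m$-agile set is $K_{m,k}$.

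We determine how much connectivity forces these structures in a large graph.

**Theorem 1.** For every $t$ there is an $N$ such that, in every $(t+2)$-connected graph with at least $N$ vertices, every set of $t$ vertices is dexterous. In particular, every sufficiently large $(2k+2)$-connected graph is $k$-linked.

**Theorem 2.** For all $a,k$ there is an $N$ such that every $(2a+1)$-connected graph with at least $N$ vertices has a $K_{a,k}$ minor, and hence an $a$-agile set of size $k$.

We do not estimate $N$.

**Previous results on linkages.** Bollobás and Thomason [5] showed that linear connectivity forces a graph to be $k$-linked. Thomas and Wollan [20] showed that $10k$ suffices. For knitted graphs see [13].

Thomassen [21] conjectured that $2k+2$ suffices. Jørgensen observed that this fails for $K_{3k-1}$ minus a matching of size $k$, and Thomassen's conjecture remained open for large graphs; see [9]. Fröhlich, Kawarabayashi, Müller, Pott and Wollan [9] proved that $2k+3$ suffices for large graphs of bounded tree-width. They report that Norin and Thomas indicated a way to obtain $2k+3$ in general. I know of no written proof of that bound.

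**Previous results on $K_{a,k}$.** Böhme, Kawarabayashi, Maharry and Mohar [3] (see also [10]) found $K_{a,k}$ minors in large $(3a+2)$-connected graphs of minimum degree at least $\frac{31}{2}(a+1)-3$. Böhme, Maharry and Mohar [4] obtained the sharp value $7$ for $a=3$ and bounded tree-width, and showed that $2a$ does not suffice. Theorem 2 gives the value $2a+1$ expected from this work. As far as I know, it was open for every $a\ge4$.

**Sharpness.** For $t\ge4$, add $t-4$ universal vertices to a large 5-connected plane graph with a face of length at least four. The result is $(t+1)$-connected. The universal vertices together with four vertices of that face do not form a dexterous set. For $t=2k$ the graph is not $k$-linked.

For Theorem 2, the $a$-th power of a long cycle is $2a$-connected. Every connected set in it spans an arc, or the whole cycle, in which it meets every $a$ consecutive vertices. In a $K_{a,k}$ model with $k$ large, one of the $k$ branch sets would lie well inside the arcs of all $a$ branch sets on the other side. Then $a$ consecutive vertices would meet $a+1$ branch sets.

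**Method.** The main new tool is Theorem 5, an exact statement about the reroutings of a system of disjoint paths. Section 5 finds many copies of such a system in a large graph, and Section 6 uses them.

Several ideas are borrowed. Long chains of separations and their auxiliary graphs come from [4, 9], and token games on them from [9]; see also [6]. Enlarging a bridge is Tutte's technique. The strips in [8] are the model for the paths that can exchange places below.

## 2. Tools

Graphs are finite and simple. The *neighbours* $N(Y)$ of a set $Y$ lie outside $Y$. A vertex is *flat* if it has degree six and its neighbours span a 6-cycle.

Choose disjoint, pairwise nonadjacent vertex sets in a graph, each with at most three neighbours, and identify each to one vertex. A plane drawing of the result is a *drawing up to flaps*, and the chosen sets are its *flaps*.

We use the following known results.

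**(T1)** [11, 19, 21] If there are no disjoint $l$–$r'$ and $l'$–$r$ paths, then the graph has a drawing up to flaps in a disc, with $l,r,r',l'$ in this order on the boundary and in no flap. Every 4-connected nonplanar graph is 2-linked.

**(T2)** [22] Let $B$ be 2-connected and not a cycle, and let $v\in V(B)$. The products $(v\,i_1)(i_1\,i_2)\cdots(i_m\,v)$ along closed walks from $v$ form a 2-transitive group on $V(B)-v$.

**(T3)** [18] In a $t$-connected graph with a $K_{2t}$ minor, any $t$ vertices lie in distinct branch sets of a $K_t$ model.

**(T4)** Let $G$ have no $K_s$ minor. Then $G$ has $O_s(|G|)$ edges, and a wall of height $\Omega_s(\operatorname{tw}G)$ [7]. For all $d,M$, every sufficiently large vertex set contains $M$ vertices at pairwise distance more than $d$ in $G-Z$, for some $Z$ with $|Z|\le s$ [2, 16].

**(T5)** (Flat wall theorem [18], with the linear bound of [12] as amended in [1].) For every $s$ there is a $c$ with the following property. Given a $cr$-wall in a $K_s$-minor-free graph $G$, there are a set $Z$ with $|Z|\le c$, an $r$-subwall, and a connected subgraph $J\subseteq G-Z$ containing that subwall. The graph $J$ has a drawing up to flaps in a disc in which the subwall appears as a plane wall. Only vertices on the boundary meet edges of $G-Z$ outside $J$.

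**(T6)** A large grid model defines a tangle of large order. Call $S$ *free* if no separation $(C,D)$ in the tangle has $S\subseteq C$ and order less than $|S|$. The free sets, up to the order of the tangle, form a matroid [17]. Suppose $S$ is free and the grid is large in terms of $g\ge|S|$. Then there are a $g\times g$ subgrid avoiding $S$ and disjoint paths from $S$ to distinct branch sets of its top row, meeting the subgrid only at their ends [15, (2.1)]. We call these paths *legs*.

We also need two planar lemmas.

**Lemma 3.** Let $P$ and $P'$ be disjoint nontrivial induced paths in $F$, from $l$ to $r$ and from $l'$ to $r'$. Suppose each component of $F-P-P'$ has neighbours on both. Designate some inner vertices of the paths as *anchors*. A *jump* is an $l$–$r$ path in $F-P'$ together with a disjoint path from an anchor on $P$ to $P'$, or the same with $P,P'$ exchanged. Assume that:

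- there are no disjoint $l$–$r'$ and $l'$–$r$ paths;
- there is no jump;
- every nonempty set avoiding the anchors and the four ends has at least four neighbours.

Then $F$ can be drawn in a disc with $P$ and $P'$ on the boundary and $l,r,r',l'$ in this order.

*Proof.* Apply (T1). A flap $\Phi$ contains an anchor, say on $P$. So it has at least two neighbours on $P$ and misses $P'$. If all its neighbours are on $P$, it consists of vertices of $P$ of degree two and can be restored.

Otherwise $N(\Phi)=\{u,w,b\}$, where $\Phi\cap P$ is the open segment between $u$ and $w$, and $b\notin P$. Add to $F[\Phi\cup N(\Phi)]$ a vertex $z$ adjacent to the anchors in $\Phi$. Disjoint $u$–$w$ and $z$–$b$ paths would give a jump. So (T1) draws this graph up to flaps with $u,z,w,b$ on the boundary.

Each new flap contains an anchor, so its neighbours are $z$ and two vertices of $P$. It is therefore a subpath of $P$ and can be restored. Every vertex of $\Phi-P$ is joined to $b$ outside $P$, and so lies on the side of $P$ containing $b$. Delete $z$ and substitute this drawing for $\Phi$.

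Now $F$ is drawn in the disc. Every edge or component outside $P\cup P'$ joins the two paths, and so lies between them. ∎

**Lemma 4.** Let $P_1,\dots,P_m$, with $m\ge3$, be disjoint nontrivial paths. Let $F$ be obtained by drawing a graph in a disc between $P_i$ and $P_{i+1}$, as in Lemma 3, for each $i$ modulo $m$. Let $I$ consist of all vertices other than the ends of the paths. Then $\sum_{v\in I}\deg v\le6|I|$. If every vertex of $I$ has degree at least six, then every vertex of $I$ whose neighbours all lie in $I$ is flat.

*Proof.* In each disc join the two left ends, join the two right ends, and triangulate. Suppose the disc has $n$ inner vertices and $b$ boundary vertices other than its corners. Its degree sum is $6n+4b+10$. The two left corners have total degree at least five, as do the two right corners. Hence the other vertices have total degree at most $6n+4b$.

Sum over the discs, noting that edges of the paths are counted twice. This gives the inequality. If equality holds, no added edge meets $I$, which gives the last assertion. ∎

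## 3. Pieces

A *piece* is a graph $H$ with sets $L=\{l_1,\dots,l_q\}$ and $R=\{r_1,\dots,r_q\}$ such that there are disjoint paths joining each $l_i$ to $r_i$. Its *interior* is $I=V(H)\setminus(L\cup R)$. An index with $l_i=r_i$, or the corresponding vertex, is a *hub*. Put $Z=L\cap R$. The other indices are *rails*.

A *linkage* is a set of $q$ disjoint $L$–$R$ paths. Its path $P_i$ starts at $l_i$ and ends at $r_{\pi(i)}$. Let $\mathcal G$ be the group generated by all these permutations $\pi$. By relabelling $R$, we may assume that any given linkage has $\pi=1$; this does not change $\mathcal G$. When a linkage is fixed, we also call $P_i$ rail $i$.

A *bridge* is a component of $H$ minus the linkage. It is *attached* to the rails on which it has neighbours. A *rung* is a path between two paths of the linkage with no inner vertex on the linkage. A vertex is *essential* if every linkage uses it.

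Let $\Gamma$ be the smallest $\mathcal G$-invariant graph on the indices that contains $ij$ whenever $i,j$ are not both hubs and some linkage has a rung between $P_i$ and $P_j$. Let $\Gamma^\circ$ be its subgraph on the rails. The *weight* of a rail is
$$w(j)=2+2\,\#\{\text{rails adjacent to }j\}+\#\{\text{hubs adjacent to }j\}.$$

Fix $\kappa$. A rail $j$ is *rich* if $w(j)>\kappa$, or if $w(j)=\kappa$ and $j$ is not a cut vertex of $\Gamma^\circ$. A piece is *$\kappa$-connected* if every nonempty subset of $I$ has at least $\kappa$ neighbours and every component of $H-Z$ contains a rail.

**Theorem 5.** Every $\kappa$-connected piece with $|I|>q^2$ has a rich rail.

### The residual digraph

Fix a linkage and call its edges *links*. For a vertex $x$ on a rail, let $x^-$ and $x^+$ be the links entering and leaving $x$, when they exist. For $x$ in a bridge, let both symbols denote that bridge.

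The *residual digraph* has the links and bridges as nodes. It has a *lane arc* $x^+\to x^-$ for each interior vertex $x$ on a rail. For each edge $xy$ of $H-Z$ that is not a link, it has the arcs $x^+\to y^-$ and $y^+\to x^-$, when these are defined. We ignore loops.

To see its meaning, form the bipartite graph with vertices $x^{\rm out}$ for $x\notin R$ and $x^{\rm in}$ for $x\notin L$. Its edges are $x^{\rm out}y^{\rm in}$ for $xy\in E(H)$ and $x^{\rm out}x^{\rm in}$ for $x\in I$. The linkage and its unused vertices give a perfect matching. The residual digraph is the usual digraph of alternating paths, with each bridge contracted. Standard matching theory [14] gives three facts.

- We can *switch* along a directed cycle to obtain another linkage. Delete its links and the vertices of its lane arcs, add the edges of its other arcs and paths through its bridges, and discard any cycles.
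- An interior vertex $x$ is inessential exactly when $x^-$ and $x^+$ lie in one strong component.
- Whether the digraph is strongly connected does not depend on the linkage.

Give the strong components distinct integer *times* $t$ that do not increase along arcs. The *lifetime* of $x$ is $[t(x^-),t(x^+)]$, where an undefined left or right end is $-\infty$ or $+\infty$. Adjacent vertices have intersecting lifetimes.

The *window* of a bounded closed interval $J$ is the piece induced by the vertices whose lifetimes meet $J$. Its interior consists of the vertices whose lifetimes lie in $J$, and these keep all their neighbours.

Suppose all interior vertices are essential. We then call the strong components *gates*. A gate contains at most one link from each rail. Switching along a cycle in a gate permutes its rails cyclically.

### Twins

Two rails are *twins* if they have the same closed neighbourhood in $\Gamma$. Adjacent rails whose transposition lies in $\mathcal G$ are twins. A *rotation* is an edge or cycle of $\Gamma^\circ$ whose cyclic permutation lies in $\mathcal G$.

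**Lemma 6.** Each of the following consists of pairwise twins:

(a) a rotation that is a clique, or contains two consecutive twins, or contains a twin of a rail outside it;

(b) the union of two rotations with different vertex sets whose intersection is a nonempty interval of both;

(c) the set of rails through a gate that is not a directed cycle.

*Proof.* All rails of a rotation have the same neighbours outside it. If one has a twin outside, that twin is adjacent to the whole rotation, and it follows that the rotation is a clique. Twinship is $\mathcal G$-invariant. These facts give (a).

For the rest, let $U$ be a set of at least two rails on which the elements of $\mathcal G$ supported in $U$ act transitively. Let $\beta=(u_1\dots u_p\,x_1\dots x_r)$ be a rotation with $p,r\ge1$, all $u_i\in U$ and all $x_i\notin U$. Put $U'=U\cup\{x_1,\dots,x_r\}$.

A rail outside $U$ with a neighbour in $U$ is adjacent to all of $U$. This applies to $x_1$. Choose $u\in U$ with $\beta(u)\in U$. If $x_i$ is adjacent to $u$, then $x_{i+1}$ is adjacent to $\beta(u)$. So every $x_i$ is adjacent to all of $U$. Applying $\beta$ to $u_px_i$ shows that $x_1$ is adjacent to $x_{i+1}$.

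Thus $x_1$ is adjacent to all of $U'-x_1$. The elements supported in $U'$ act transitively on it, so $U'$ consists of twins. This proves (b). For (c), start with a nonspanning directed cycle and add directed ears. ∎

## 4. Proof of Theorem 5

Call a piece *tame* if it is $\kappa$-connected and has no rich rail. Call a rail *light* if its weight is less than $\kappa$.

**Proposition 7.** In a tame piece, every interior vertex is essential, and no linkage has an interior vertex on a light rail.

A *subpiece* is a piece $H'\subseteq H$ with two properties. Some linkage of $H$ meets $H'$ exactly in a linkage of $H'$ consisting of subpaths of distinct paths. Also, the interior vertices of $H'$ keep all their edges. Windows are subpieces.

Every subpiece of a tame piece is tame. Indeed, its linkages extend to $H$, so $\Gamma(H')\subseteq\Gamma(H)$ and weights do not increase. A rail that keeps weight $\kappa$ keeps its rail neighbours and remains a cut vertex. Finally, a component of $H'$ minus its hubs that contains no rail would be a bridge in $H$ with at most one neighbour on each path. It is attached to some rail $j$ of $H$, so it would have fewer than $w(j)\le\kappa$ neighbours.

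**Proposition 7 implies Theorem 5.** Suppose $H$ is tame. Fix a linkage and let $n_j$ be the number of interior vertices on rail $j$. If $n_p>0$, then $w(p)=\kappa$ and $p$ is a cut vertex of $\Gamma^\circ$.

Such a rail lies in no rotation. The rest of a rotation would lie in one component of $\Gamma^\circ-p$, yet be adjacent to the neighbours of $p$ in the others. So each link of $p$ is a gate by itself.

Let $j$ be a rail adjacent to $p$, and let $x$ be an interior vertex on $p$. In the window of the lifetime of $x$, rail $p$ is not light, so $j$ is not a hub there. Thus some link of $j$ has its time strictly inside that lifetime. Hence $n_p\le n_j+1$.

Every component of $\Gamma^\circ$ has a vertex $j$ that is not a cut vertex, and for it $n_j=0$. Therefore $|I|\le q^2$. ∎

For the rest of this section, $H$ is a counterexample to Proposition 7 with $|V(H)|+|E(H)|$ minimum.

### 4.1. Some vertex is inessential

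Suppose not. Fix a linkage with an interior vertex $v$ on a light rail $j$. Choose $v$ with inclusion-minimal lifetime $J=[t_1,t_2]$. Let $Y$ be the set of vertices with lifetime $J$. The rails through the gates at $t_1$ and $t_2$ lie in the orbit of $j$, so they are light.

Suppose a neighbour $x$ of some $y\in Y$ has lifetime properly contained in $J$. Its rail is not light, so its lifetime avoids $t_1$ and $t_2$. In the window of that lifetime, $y$ is a hub, so the rail of $x$ becomes light. This is a smaller counterexample.

Hence the lifetime of each neighbour of $Y$ contains $t_1-\frac12$ or $t_2+\frac12$. So $Y$ has at most two neighbours on each rail. If the rails meeting $Y$ are twins, then $|N(Y)|\le w(j)<\kappa$, a contradiction.

Otherwise, by Lemma 6, both gates are directed cycles of length at least three. Then $v$ has two neighbours whose lifetimes end at $t_1$ and two whose lifetimes begin at $t_2$. Of its other neighbours, none is on rail $j$, at most one is on each rail through the gate at $t_1$, and at most two are on each remaining rail. At least two rails through that gate are adjacent to $j$. So $\deg v\le w(j)<\kappa$, again a contradiction.

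The window of the lifetime of an inessential vertex is a counterexample, so it equals $H$. Thus **the residual digraph of $H$ is strongly connected**. By minimality, no edge has both ends in $L$ or both in $R$.

### 4.2. Enlarging a bridge

Call a bridge *mixed* if it is attached to two rails that are not twins.

**Claim 1.** Some linkage has a mixed bridge.

*Proof.* If all rails were twins, none would be a cut vertex, and $|N(I)|\le w(j)<\kappa$. So there are at least two twin classes.

Suppose no linkage has a mixed bridge. Take a bridge $B$, attached to the twin class $K$. Let $F$ be the piece induced by $Z$, the rails in $K$ and the bridges attached to them. Consider the window of $F$ at the time of $B$.

Each interior vertex $x$ of this window is avoided by some linkage of $F$. If $x$ had a neighbour outside $F$, that neighbour would lie on a rail outside $K$, and the new bridge containing $x$ would be mixed. So the window is a subpiece of $H$ and a smaller counterexample. ∎

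Call a mixed bridge $W$ *optimal* if every interior vertex of $H-W$ is essential in $H-W$. It is then the only bridge of its linkage.

**Claim 2.** Every mixed bridge is contained in an optimal bridge of some linkage.

*Proof.* Choose a maximal mixed bridge $W$ containing it, over all linkages. Suppose some $x\in N(W)$ is inessential in $H-W$. Over all such $x$, choose a cycle $C$ of the residual digraph of $H-W$ that uses the lane arc of $x$ and has as few non-lane arcs as possible. Switch along $C$. This gives paths $P'_j$, a permutation $\pi$ and a bridge $W'\supsetneq W$.

Let $y\in N(W)$ lie on $P_j$. If $C$ has no link of $P_j$ before $y$, then $y\in P'_j$. If it has none after $y$, then $y\in P'_{\pi^{-1}(j)}$.

Otherwise let $\alpha,\beta$ be the first and last links of $P_j$ that lie on $C$. Follow $C$ from $\alpha$ to $\beta$ and return by lane arcs. This closed walk contains a cycle using the lane arc of $y$. By the choice of $C$, its segment from $\beta$ to $\alpha$ consists of lane arcs. All vertices between $\alpha$ and $\beta$ therefore join $W'$, which is attached to both $P'_j$ and $P'_{\pi^{-1}(j)}$.

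The last case applies to $x$, on rail $i$, say. As $W'$ is not mixed, $i$ and $\pi^{-1}(i)$ are twins. So $\pi$ preserves their twin class. But $W$ is attached to a rail $j$ outside that class, and $W'$ is attached to $j$ or $\pi^{-1}(j)$. So $W'$ is mixed, a contradiction.

Thus no inessential vertex of $H-W$ is adjacent to $W$. If one existed, the window of its lifetime in $H-W$ would be a smaller counterexample. ∎

For an optimal $W$, no link joining $L$ to $R$ lies on a cycle in a gate of $H-W$. Otherwise we could switch along that cycle and delete the link, keeping the vertices of $W$ inessential.

### 4.3. The rails around an optimal bridge

The next lemma does not assume tameness or minimality.

**Lemma 8.** Let a piece $H$ have a linkage with exactly one bridge $W$ and a strongly connected residual digraph. Assume that:

- all interior vertices of $H-W$ are essential in $H-W$;
- no edge has both ends in $L$ or both in $R$;
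- no link joining $L$ to $R$ lies on a cycle in a gate of $H-W$.

Obtain $\Lambda$ from $H-Z$ by contracting each rail to a vertex and $W$ to a vertex $*$. Its edges can be labelled *good* or *bad* so that:

1. edges at $*$ are good, and the product of the transpositions along any closed good walk from $*$ lies in $\mathcal G$;
2. every bad edge comes from a directed cycle in a gate, and every such cycle has at most one arc that gives a bad edge.

*Proof.* For an arc $e$, let $\tau(e)$ be the transposition of the corresponding vertices of $\Lambda$, or the identity if they coincide. For a directed path $S=e_1\dots e_n$, put $\tau(S)=\tau(e_1)\cdots\tau(e_n)$.

Times in $H-W$ do not increase along a directed cycle through $*$, apart from its passage through $*$. Read backwards, the cycle moves one path into $W$, then moves one path after another into the place just vacated, and finally moves the first path out of $W$. Hence $\tau(C)$ is the permutation obtained by switching along such a cycle $C$. In particular $\tau(C)\in\mathcal G$.

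Call an arc *external* if it is not inside a gate. A link is an *entry* if an external arc enters it, and an *exit* if one leaves it. Every link is at least one of these. For a one-node gate this follows from strong connectivity. Any other link has an interior end, and so meets a lane arc.

For an external arc $\alpha\to\beta$, any path from $*$ to $\alpha$ and any path from $\beta$ to $*$ form a cycle with it. We may therefore define cosets
$$\varphi(\alpha)=\mathcal G\,\tau(S),\qquad \varphi(\beta)=\mathcal G\,\tau(S')^{-1},$$
where $S$ is any path from $*$ to the exit $\alpha$, and $S'$ is any path from the entry $\beta$ to $*$. Put $\varphi(*)=\mathcal G$.

A path $S$ within a gate from an entry $\alpha$ to an exit $\beta$, possibly trivial, also extends to a cycle through $*$. So the two definitions agree where both apply, and
$$\varphi(\beta)=\varphi(\alpha)\tau(S).\tag{1}$$
Equation (1) holds for external arcs as well. In particular $\varphi$ is constant on each rail. Call $ij$ good if $\varphi(j)=\varphi(i)(i\,j)$. Statement 1 follows, and bad edges come only from arcs inside gates.

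Let $V$ be a directed cycle in a gate. Some path from an entry to an exit in that gate uses all but one arc of $V$:

- If $V$ has both an entry and an exit, omit an arc from an exit to an entry.
- If it has no exit, go around $V$ and then follow a shortest path from $V$ to an exit.
- If it has no entry, argue symmetrically.

Every node on this path is an entry or an exit. Applying (1) to the path and to its initial or final segments shows that all its arcs give good edges. ∎

Consequently, two rails in one component of $\Lambda-*$ are joined there by a good path. If its ends are attached to $W$, this path closes to a rotation.

**Claim 3.** There is an optimal bridge $W$ of one of the following kinds.

(A) $H-W-Z$ is the disjoint union of two nonempty unions of components $T,T'$, and no rail of $T$ attached to $W$ is a twin of a rail of $T'$ attached to $W$.

(B) $\Lambda$ is a cycle $*\,c_1\dots c_m$, possibly with the chord $c_1c_m$. Here $m\ge4$, and $c_1\dots c_m$ is a rotation with no two consecutive twins.

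*Proof.* Take an optimal $W$. Suppose first that two attached rails that are not twins lie in one component of $\Lambda-*$. A good path between them gives a rotation $U=c_1\dots c_m$ and a good cycle $C=*\,c_1\dots c_m$. By Lemma 6(a), $U$ is not a clique, has no consecutive twins and has no twin outside it. In particular $m\ge4$.

No good path outside $C$, including a chord, joins two vertices of $C$. Otherwise (T2) and Lemma 8 would make $U$ a clique. Thus a gate cycle meeting $U$ meets it in an interval of both. By Lemma 6(b), its set of rails is $U$.

It follows that a gate meeting a rail of $U$ meets only rails of $U$. Moreover, the only possible chord of $C$ is $c_1c_m$, and each component of $\Lambda-C$ has exactly one neighbour on $C$. So $c_1,c_m$ are the only attached rails in their component of $\Lambda-*$.

Now suppose $\Lambda-*$ is disconnected. If a component as above exists, take it as $T$. Otherwise the attached rails in each component are twins, and we let $T$ be the union of the components belonging to one twin class. Either way (A) holds.

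We may therefore assume that $\Lambda-*$ is connected for every optimal bridge. Then $C$ exists. If (B) fails, some component $S$ of $\Lambda-C$ has its neighbour $c$ in $U$.

Let $\alpha,\beta$ be the first and last links of rail $c$. A directed path from $\alpha$ to a link of $S$, avoiding $*$, could be continued to rail $c$ and back to $\alpha$. This would put a link of $S$ in the gate of $\alpha$, which is impossible. Symmetrically, no path avoiding $*$ leads from $S$ to $\beta$.

So all neighbours of the rails of $S$ on rail $c$ are interior vertices. There is also a cycle avoiding $S$ that runs from $*$ to $\beta$, by lane arcs to $\alpha$, and back to $*$. Switch along it. The interior of rail $c$ now lies in a bridge attached to the path from $l_c$ and to a rail of $S$.

This bridge is mixed, and it separates $S$ from $l_c$ in $H-Z$. An optimal bridge containing it has $\Lambda-*$ disconnected, a contradiction. ∎

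### 4.4. Kind (A) is impossible

Let $Q$ be the set of rails attached to $W$, and $h$ the number of hubs adjacent to $W$. In $\Gamma$, the set $Q$ is a clique adjacent to all these hubs. Since $W$ is mixed, some $j\in Q$ has a further neighbour.

If $j$ has a further rail neighbour, then $w(j)\ge2|Q|+h+2$. Otherwise $w(j)\ge2|Q|+h+1$ and $j$ is not a cut vertex, so $j$ is light. In both cases
$$\kappa\ge2|Q|+h+2.\tag{2}$$

Write $u\prec w$ if the residual digraph of $H-W$ has a possibly trivial path from $w^-$ to $u^+$. This holds when $u$ precedes $w$ on a rail.

**(X)** *If $u\prec w$ in $T$ and $u'\prec w'$ in $T'$, there are no disjoint $u$–$w'$ and $u'$–$w$ paths with interiors in $W$.*

Suppose there are. Joining $u$ to $w$ through $W$ and switching gives a permutation $\pi_1$ of the rails of $T$. Similarly $u',w'$ give a permutation $\pi_2$ of those of $T'$. Using the two supposed paths instead gives $\pi_1\pi_2(i\,i')$, where $i,i'$ are the rails of $u,u'$. Hence $(i\,i')\in\mathcal G$. So $i,i'$ are twins, contrary to (A).

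**Claim 4.** Let $Y\subseteq W$ have at least three neighbours on a rail of $T$. Then for some rail $P'$ of $T'$ there are two disjoint $Y$–$P'$ paths in $H[W\cup P']$. The same holds with $T,T'$ exchanged.

*Proof.* Suppose not. For each attached rail $P'$ of $T'$, some vertex $b=b(P')$ separates $Y$ from $P'$ in $H[W\cup P']$. Let $Y_{P'}$ be the set of vertices of $W$ separated from $P'$ by $b$, including $b$ if $b\in W$. Choose $b$ with $Y_{P'}$ maximal. If $b\in P'$, then $Y_{P'}=W$.

Every path in $W$ with both ends in $Y_{P'}$ stays in $Y_{P'}$. Hence $Y^*=\bigcap Y_{P'}$ is connected and contains $Y$. Let $\Sigma$ be the set of $y\in T$ such that $u\prec y\prec w$ for some $u,w\in N(Y^*)\cap T$.

We show that $N(\Sigma)\cap W\subseteq Y^*$. Suppose $y\in\Sigma$ has a neighbour $x\in W\setminus Y_{P'}$. By maximality and Menger's theorem, there are disjoint paths from $b$ and $x$ to $P'$. They avoid $Y_{P'}-b$. Let their ends be $u'\prec w'$.

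If the path from $b$ ends at $w'$, extend it through $Y_{P'}$ to $u$. Otherwise extend it to $w$. Extend the other path to $y$. In both cases we contradict (X).

Consider the piece $H[T\cup Z\cup Y^*]$ and its window at the time of the bridge $Y^*$. The interior of this window is $Y^*\cup\Sigma$. Make all the vertices $b(P')$ into new hubs, adding them if necessary, and call the result $H'$. Its interior vertices keep all their neighbours from $H$.

Every linkage of $H'$ gives a linkage of $H$ with $T'$ unchanged. A rung ending at $b(P')$ extends to a rung ending on $P'$. So weights do not increase, and every rail adjacent to a new hub is light. A component of $H'$ minus its hubs without a rail would lie in $W$ and have at most $|Q|+h<\kappa$ neighbours. Thus $H'$ is tame.

The middle one of three neighbours of $Y$ on a rail lies in $\Sigma$. Its neighbour in $Y$ is either an inessential vertex of $H'$ or a new hub. In the second case its rail is light. So $H'$ is a smaller counterexample. ∎

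In particular, **every vertex of $W$ has at most two neighbours on each rail**.

For $Y\subseteq W$ put
$$\nu_P(Y)=\min(2,|N(Y)\cap P|),\qquad f(Y)=|N(Y)\cap W|+\sum_{P\in Q}\nu_P(Y).$$
Each summand is submodular, and each $\nu_P$ is monotone. Choose a nonempty $Y$ minimizing $f$. Passing to a component, we may take $Y$ connected.

We have $f(Y)\le f(W)\le2|Q|$. By (2), $Y$ has at least three neighbours on some rail $P$, say in $T$. Claim 4 gives a rail $P'$ of $T'$ and disjoint $Y$–$P'$ paths $S_1,S_2$.

The rails $P,P'$ are adjacent and are not twins, so no linkage exchanges just these two. By (T1), $H[W\cup P\cup P']$ has a drawing up to flaps with their four ends on the boundary.

*No flap meets $Y$.* Put $f_0=|N(\cdot)\cap W|+\nu_P+\nu_{P'}$. Let $\Phi$ be a flap and $Y'=\Phi\cap W$. A flap that meets a rail has at least two neighbours on it, so $f_0(Y')\le3$. The paths $S_1,S_2$ and the neighbours on $P$ give $f_0(Y\cup Y')\ge4$. By submodularity, $f_0(Y\cap Y')<f_0(Y)$. Hence $f(Y\cap Y')<f(Y)$, and $Y\cap Y'$ is empty.

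Let $P''=P'\cup((S_1\cup S_2)-Y)$. A flap meeting both $P$ and $P''$ would have at least four neighbours. Join the left ends of $P,P'$ in the drawing, and contract the images of $P,P''$ to vertices $z,z'$. We obtain a planar graph on $Y\cup\{z,z'\}$ containing the edge $zz'$.

For $x\in Y$, let $a(x)$ be the number of the sets $P,P''$ in which $x$ has a neighbour. Outside $Y\cup Z$, the vertex $x$ has at most $f(Y)-2(2-a(x))$ neighbours. By (2), it has at least $6-2a(x)$ neighbours in $Y$. The planar graph therefore has at least
$$\sum_{x\in Y}(3-a(x))+\sum_{x\in Y}a(x)+1=3|Y|+1$$
edges on $|Y|+2$ vertices. This contradicts Euler's formula.

### 4.5. Kind (B) is impossible

Edges between two consecutive rails do not cross, since a crossing would transpose the rails. The rails are induced, since their interior vertices are essential in $H-W$.

Let $P,P'$ be the rails $c_1,c_m$. We apply Lemma 3 to $F=H[W\cup P\cup P']$. The anchors are the inner vertices of $P$ with a neighbour on $c_2$, and those of $P'$ with a neighbour on $c_{m-1}$.

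All rails are adjacent in $\Gamma$ to the same hubs, say $h$ of them, and no rail is a cut vertex. Thus
$$\kappa>6+h.\tag{3}$$
This gives the third condition of Lemma 3. The first holds because $c_1,c_m$ are not twins.

Suppose there is a jump. By symmetry it consists of a path $P^*$ replacing $P$ and a disjoint path $J$ from an anchor $y_0\in P$ to $P'$. Let $J'$ be the segment of $J$ from its last vertex on $P$ to $P'$. The path $P^*$ bypasses $y_0$ through a component $K$ of $W-J'$. Let $u,w$ be the first and last neighbours of $K$ on $P$. Let $S$ be the open segment between them, so $y_0\in S$.

There is a path from $S$ to $P'$ with interior in $W-K$. Otherwise $J'$ starts outside $S$, and all neighbours of $K\cup S$ in $F-P'$ lie in $\{u,w\}\cup J'$. Then $P^*$ uses both $u$ and $w$, and $J$ cannot get from $y_0$ to $J'$.

If $S$ has a neighbour on $P'$, use that edge as the path, replace $K$ by $W$, and redefine $u,w,S$. In either case $B=S\cup(W-K)$ is connected. Let our path run from $y\in S$ to $y'\in P'$. The set $K$ has no neighbour on $P'$ except possibly $y'$, since another would let us transpose $P$ and $P'$.

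Delete the edges from $K$ to $y'$ and contract $K$ to a vertex $z$. The residual digraph stays strongly connected. Indeed, arcs can be lost only when $K=W$ and $yy'$ is an edge. They are then replaced by the routes
$$*\to w^-\to\dots\to y^+\to y'^-,\qquad y'^+\to y^-\to\dots\to u^+\to *.$$

In this new piece, reroute $P$ along $uzw$. Now $B$ is the only bridge. Deleting $B$ and the hubs leaves $H-W-Z$ with $S$ replaced by a vertex of degree two. This creates no new residual cycles, so Lemma 8 applies.

The bridge $B$ is attached to $c_2$ and $c_m$. A good path between them is $c_2c_3\dots c_m$ or $c_2c_1c_m$. So one of these is a rotation of the new piece, and hence of $H$. By Lemma 6(b), all rails are twins, a contradiction.

Thus there is no jump. By Lemmas 3 and 4, some interior vertex has at most six neighbours outside $Z$. It has at most $h$ neighbours in $Z$, contrary to (3). This proves Proposition 7 and Theorem 5. ∎

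## 5. Strips in large graphs

Let $\Gamma$ be a graph whose vertices are divided into rails and hubs. Assume that $\Gamma^\circ$ is nonempty and connected and that every hub has a rail neighbour. Weights and rich rails are defined as before.

A *$\Gamma$-strip of length $n$* in $G$ identifies the hubs with a set $Z\subseteq V(G)$, and has disjoint connected sets $B(j,i)\subseteq V(G)\setminus Z$ for each rail $j$ and each *column* $1\le i\le n$. The set $B(j,i)$ is adjacent to $B(j,i+1)$, to $B(j',i)$ whenever $jj'\in E(\Gamma^\circ)$, and to every hub adjacent to $j$.

The strip is *accessible from $X$* if there is a separation $(C,D)$ such that:

- $X\subseteq C$, the strip lies in $D$, and $D\setminus C\ne\emptyset$;
- $C\cap D$ consists of $Z$ and at most one vertex from each set $B(j,1)$ and $B(j,n)$;
- in each end column, some set is disjoint from $X$.

The vertices of $C\cap D$ are the *ports*.

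**Proposition 9.** Fix $\kappa$, $s$ and a function $\ell$. Let $G$ be a sufficiently large $\kappa$-connected graph, and let $X\subseteq V(G)$ with $|X|\le\kappa$. Then one of the following holds.

(i) $G$ has a $K_s$ minor.

(ii) For some $Z$ with $|Z|\ge\kappa$, at least $s$ components of $G-Z$ have neighbourhood $Z$.

(iii) There is a $\Gamma$-strip of length at least $\ell(|\Gamma|)$, accessible from $X$, with a rail $p$ satisfying one of the following:

- (a) $w(p)>\kappa$;
- (b) $w(p)=\kappa$ and $p$ is not a cut vertex of $\Gamma^\circ$; if $\Gamma^\circ$ is a cycle of length at least four, then some hub is not adjacent to $p$;
- (c) $p$ has exactly two rail neighbours and is adjacent to all hubs, $|Z|=\kappa-6$, and $G-Z$ has $s$ flat vertices with disjoint closed neighbourhoods.

We first explain how pieces give strips. The *type* of a piece records its hubs and all pairs (permutation, graph of rungs) realized by its linkages. It determines $\mathcal G$ and $\Gamma$. For each $q$ there are finitely many types.

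Suppose disjoint paths pass in the same order through many pieces of one type, disjoint except for their hubs, and induce a linkage in each. Every element of $\mathcal G$ is a product of boundedly many permutations of linkages. So, using boundedly many pieces, we can permute the paths, realize any chosen edge of $\Gamma$ by a rung, and permute them back. Doing this for all edges gives one column. We call this construction *repetition*.

*Proof of Proposition 9.* Take a sequence of counterexamples $(G,X)$ with $|G|\to\infty$. We pass to subsequences freely. *Bounded* means bounded along the sequence, and *large* means tending to infinity. No $G$ has a $K_s$ minor.

### Step 1. For each $\theta$, chains of separations of order at most $\theta$ have bounded length

Otherwise take the least $\theta$ for which this fails. Dividing a long chain into blocks, we find a long chain with no separation of smaller order between its first and last members. By Menger's theorem, $\theta$ disjoint paths join its first and last separators, meeting each separator once.

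The graph between any two members is a piece, labelled by these paths. By Ramsey's theorem, we may assume that all these pieces have the same type.

If there are no rails, all separators are equal, and deleting this separator leaves many components. Many have the same neighbourhood, which gives (ii).

Otherwise keep only the component of each piece minus its hubs that contains a fixed rail, together with its adjacent hubs $Z$. The resulting pieces are $\kappa$-connected and have a common graph $\Gamma$, with $\Gamma^\circ$ connected. After thinning the chain, each has more than $\theta^2$ interior vertices. Restrict to a long stretch disjoint from $X\setminus Z$.

Repetition gives a long accessible $\Gamma$-strip, and Theorem 5 gives a rich rail $p$. So (a) or (b) holds unless $\Gamma^\circ$ is a cycle of length at least four, $p$ is adjacent to all hubs, and $|Z|=\kappa-6$. We show that (c) holds in that case.

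In the piece formed by the whole stretch, choose a linkage maximizing the number of vertices in bridges attached to two rails. Subject to this, make it as short as possible.

Let $F_P$ consist of a rail $P$ and the bridges attached to no other rail. Rerouting $P$ within $F_P$ does not decrease the maximized quantity. It increases that quantity if it frees a vertex with a neighbour outside $F_P\cup Z$. Hence $P$ is induced, and no bridge in $F_P$ bypasses such a vertex. Any bridge in $F_P$ would therefore lie in an interior set with at most two neighbours outside $Z$, which is impossible.

So every bridge is attached to exactly two rails, and these are consecutive. Apply Lemma 3 between each consecutive pair, with the inner vertices that have further non-hub neighbours as anchors. A transposition of consecutive rails is not an automorphism of $\Gamma^\circ$, and a jump would give a chord of $\Gamma^\circ$. So the lemma applies. Lemma 4 then gives flat vertices in all the middle pieces, and (c) holds.

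This proves Step 1. In particular, deleting boundedly many vertices from $G$ leaves boundedly many components.

### Step 2. There is a constant $c$ with $\operatorname{tw}G[Y]<c\log(2|Y|)$ for all nonempty $Y$

By (T4), it suffices to show that the number of vertices in a wall of $G$ is exponential in its height. Apply (T5) to a wall, obtaining $Z$ and a drawing. For a sufficiently large constant $M$, take in the flat subwall an $M\times M$ array of subwalls whose outer cycles bound disjoint discs. Their heights can be a constant fraction of the original height.

Call a set *low* if it is a component of a flap, a vertex of degree at most five in $G-Z$, or a flat vertex of $G-Z$. A low set has at least $\kappa-6$ neighbours in $Z$, with equality only for a flat vertex.

Suppose each disc has a low set strictly inside it. We obtain an $M\times M$ grid model with a low set in every branch set. Colour the branch sets by the neighbourhoods of their low sets in $Z$.

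For any fixed $g$ and sufficiently large $M$, some subgrid divides into $g\times g$ blocks that all contain a common colour $Z'$. Indeed, if a block misses a colour, pass to that block and repeat. Merging each block gives a grid model whose branch sets are all adjacent to every vertex of $Z'$.

Take a separation $(C,D)$ of minimum order in its tangle with $X\cup Z'\subseteq C$. The set $C\cap D$ is free and contains $Z'$. Apply (T6) to it. Use the first $|C\cap D|+3$ rows as rails, and join the legs of the ports outside $Z'$ to distinct left ends by nested paths.

For sufficiently large $g$ this is an accessible strip of the required length. Here $\Gamma^\circ$ is a path and every rail is adjacent to all of $Z'$. A middle rail satisfies (a) or (c), a contradiction.

So some disc has no low set inside it. Let $C_1,C_2,\dots$ be the concentric wall cycles strictly inside it, starting at the centre. Let $n_i$ count the vertices strictly inside $C_i$. For the plane graph bounded by $C_i$, Euler's formula gives
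$$\sum_{v\text{ inner}}(\deg v-6)+2\sum_{F\text{ inner face}}(|F|-3)\le2|C_i|.$$
Every inner vertex has degree at least seven, or has degree six and meets a nontriangular face. So the left side is at least $n_i/2$. Hence $|C_i|\ge n_i/4$ and $n_{i+1}\ge\frac54n_i$. The cycles grow exponentially, as required.

### Step 3. Many small sets linked to one grid

We use the following *splitting* observation. Suppose $\operatorname{tw}G[Y\cup N(Y)]<w$ and $|Y|\ge100w$. Then $Y$ has two disjoint subsets $Y'$, each satisfying
$$|Y|/10\le|Y'|\le|Y|/5,\qquad |N(Y')|\le|N(Y)|/3+10w.$$
To see this, delete at most ten bags of a tree-decomposition so that every component has at most $|Y|/10$ vertices of $Y$. Form four disjoint groups of components of the required size. Two of them contain at most a third of $N(Y)$ each.

By Step 2 there is a constant $c'$ such that splitting preserves $|N(Y)|\le c'\log|Y|$ whenever $|Y|$ is sufficiently large. Fix a sufficiently large constant $r$ and put $m_0=\lceil c'\log r\rceil$. Every large set with bounded neighbourhood then contains a large number of disjoint sets $Y$ with $r/10\le|Y|\le r$ and $|N(Y)|\le m_0$.

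Each such $Y$ has $O((m_0+1)^s)$ components, with a constant independent of $r$. Fewer than $s$ components can have $s$ common neighbours, and Step 1 bounds the number with a given neighbourhood of size less than $s$. We may thus choose $r$ so that each $Y$ has a component $K$ with
$$5(m_0+s)^3<|K|\le r,\qquad |N(K)|\le m_0.\tag{4}$$

Let $M_1$ be sufficiently large for Step 4; it depends only on $m_0,s,\kappa,\ell$. Put $M_2=M_1+\kappa+s$ and $\theta'=M_2m_0+\kappa+s$.

*We claim that there are a large connected set $A$ with bounded neighbourhood and a constant $b\ge r$ such that deleting at most $\theta'$ vertices from $G[A]$ always leaves a component with at least $|A|-b$ vertices.*

Let $d\ge1$ bound the ratio of edges to vertices in minors of $G$, and take an integer $\theta\ge d(\theta'+2)$. By Step 1, there is a large set $A_0$ with at most $\theta$ neighbours such that no subsequence has a large proper subset with at most $\theta$ neighbours.

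Start with a large component of $A_0$. If the claim fails, we can repeatedly delete at most $\theta'$ vertices from a large connected set and obtain two large components. This gives $\theta$ disjoint large connected subsets of $A_0$ whose neighbours all lie in a set of size at most $\theta+\theta\theta'$. Contract them and count edges. One has at most $d(\theta'+2)\le\theta$ neighbours, contrary to the choice of $A_0$. The claim follows.

The tree-width of $G[A]$ is large, since otherwise splitting would contradict Step 1. Fix a large grid model in $G[A]$ and its tangle in $G$. Every separation $(C,D)$ in this tangle of order at most $\theta'$ has $|C\cap A|\le b$.

Take a large family of disjoint connected sets $K_i\subseteq A$ satisfying (4). By (T4), there is a set $Z_1$ with $|Z_1|\le s$ such that a large subfamily lies in the largest component of $G'=G[A]-Z_1$, at pairwise distance more than $2b+2$.

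Replace each $K_i$ by a connected superset in $G'$ with at most $b$ vertices and with $S_i=N_{G'}(K_i)$ as small as possible. Pass to a large subfamily in which $|S_i|=m$ and $N_G(K_i)\setminus S_i=Z_0$ are fixed. Then $1\le m\le m_0$, and $|Z_0|<s$ because there is no $K_s$ minor.

Take a separation $(C_0,D_0)$ of minimum order in the tangle with $X\cup Z_0\subseteq C_0$. The set $S_0=C_0\cap D_0$ is free and has at most $\kappa+s$ vertices. Keep $M_2$ sets $K_i$ for which $K_i\cup S_i$ misses $C_0$. It follows that $Z_0\subseteq S_0$.

The union of these $M_2$ sets $S_i$ is free. Suppose it lies in $C$, where $(C,D)$ is in the tangle and has order less than $M_2m$. The large component of $G'-(C\cap D)$ lies in $D\setminus C$. It misses every $S_i$, and hence every $K_i$.

So the component of $G'-((C\cap D)\setminus K_i)$ containing $K_i$ has at most $b$ vertices. By the choice of $K_i$, it has at least $m$ neighbours in $G'$, all in $C\cap D$. These neighbourhoods are disjoint by the distance condition, a contradiction.

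By matroid augmentation, we can discard $\kappa+s$ of the sets $K_i$ so that $S_0$ together with the remaining $S_i$ is free. Apply (T6), taking a large subgrid. This subgrid avoids $C_0$ and all remaining $K_i$. So do the legs, apart from their first vertices in $S_0$. By using further rows, we may space the legs as widely as we wish along the top row.

### Step 4. Building the strip

**Making the legs consecutive.** After passing to a subfamily, there are at most $m$ disjoint intervals of the top row, called *zones*, with two properties. Each $K_i$ has all its legs in the zones and at least one in each. Within a zone, the intervals spanned by the legs of different $K_i$ are disjoint.

This follows by induction on $m$. Either many of the intervals spanned by all $m$ legs are disjoint, or many contain a common point between legs. In the second case, fix the number of legs on each side of the point and apply induction to both sides in turn.

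By the Erdős–Szekeres theorem, we may also assume that the $K_i$ occur in the same or the reverse order in all zones. Divide them into consecutive groups of $m+1$. Discard each group whose span in some zone contains a leg from $S_0$.

Keep the first set of each group. Assign a different other member of the group to each of its legs outside the first zone. In each further zone, join these legs to legs of their assigned members by nested paths in the top $m$ rows. Continue through the assigned connected sets to legs in the first zone.

Extend the resulting legs, and those of $S_0$, downwards and remove the top $m$ rows from the grid. The legs of each remaining $K_i$ now span an interval containing no other legs. Keep a long run of these intervals with no leg from $S_0$ between them.

**Finding a piece in each $K_i$.** Write $S_i=\{s_1,\dots,s_m\}$ in the order of the legs, and put $F=G[K_i\cup S_i]$. Define pairs $(A_e,B_e)$ for $0\le e\le2m$ by
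$$A_{2j-1}=A_{2j}=\{s_1,\dots,s_j\},\quad B_{2j-1}=\{s_j,\dots,s_m\},\quad B_{2j}=\{s_{j+1},\dots,s_m\}.$$
Take the leftmost separation of minimum order between $A_e$ and $B_e$ in $F$. By submodularity these form a chain from $(\emptyset,V(F))$ to $(V(F),\emptyset)$.

Their separators cover at most $(2m+1)m$ vertices. By (4), more than $(m_0+s)^2$ vertices lie strictly between some two consecutive separations. All these vertices are in $K_i$.

One of these two separations has odd index $2j-1$, and is also a separation for the other pair. Conversely, adding $s_j$ to both sides of the other gives a separation for the odd pair. So their orders differ by at most one. If they differ, make this addition. Both are now minimum separations for the same pair $(A_e,B_e)$.

A maximum family of disjoint $A_e$–$B_e$ paths therefore induces a linkage of the graph between the two separations. Add $Z_0$ as hubs. Treat every other trivial path as a rail by giving it a dummy pendant right end. We obtain a $\kappa$-connected piece with $q\le m_0+s$ and more than $q^2$ interior vertices. By Theorem 5 it has a rich rail.

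**Joining the pieces.** We may assume that the number $\lambda$ of these paths is the same for all $i$. Run paths along the first $\lambda+|S_0|+2$ rows. At each $K_i$, the top $\lambda$ paths go up the appropriate legs of $A_e$, follow the paths in $F$, and return down the legs of $B_e$. This can be done disjointly because $A_e$ precedes $B_e$. If $s_j$ lies in both, contract its leg into row $\lambda$.

Label the pieces by these long paths. Many pieces have the same type and are followed by the same order of paths on the rows. Repetition and the vertical grid edges give a $\Gamma$-strip. Here $\Gamma$ consists of the graph of the pieces, without isolated hubs, together with a path through all the rows.

The graph $\Gamma^\circ$ is connected and has a leaf, so it is not a cycle. The rich rail stays rich. Join the legs of the non-hub vertices of $S_0$ to distinct left or right ends by nested paths. Then $(C_0,D_0)$ makes the strip accessible.

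All losses in this step depend only on $m_0,s,\kappa$. So a sufficiently large $M_1$ gives the required length, and (a) or (b) holds. This contradiction proves Proposition 9. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 2.** Apply Proposition 9 with $\kappa=2a+1$, $s=a+k$, $\ell\equiv k$ and $X=\emptyset$. Outcomes (i) and (ii) give the minor directly.

In outcome (iii), $w(p)\ge2a+1$, so $p$ has at least $a$ neighbours in $\Gamma$. For a rail neighbour $j$ take the branch set $\bigcup_iB(j,i)$, and for a hub neighbour take the hub. Each is adjacent to all of $B(p,1),\dots,B(p,k)$. ∎

For Theorem 1 we need one more lemma.

**Lemma 10.** Let $F$ be 6-connected. Let $J,J'$ be disjoint sets of flat vertices, where the vertices of $J\cup J'$ have pairwise disjoint closed neighbourhoods. Then $F-J$ or $F-J'$ is 2-linked.

*Proof.* For every $J''\subseteq J\cup J'$, the graph $F-J''$ is 4-connected. Indeed, suppose it has a cut $S$ with $|S|\le3$. A vertex of $J''$ with neighbours in two components of $F-J''-S$ has at least two vertices of $S$ on its 6-cycle. There is at most one such vertex, so $F$ has a cut of size at most four, a contradiction.

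Suppose $F-J$ and $F-J'$ are both planar. The graph $F-J-J'$ has a unique plane embedding, and its facial cycles are induced. Each vertex of $J\cup J'$ can be inserted in this embedding, so its 6-cycle bounds a face. These faces are distinct. Hence $F$ is planar, which is impossible with minimum degree six. Now apply (T1). ∎

**Proof of Theorem 1.** Fix a partition of a set $X$ of $t$ vertices, and call its classes *colours*. A singleton class can be deleted, using induction on $t$. So assume every class has at least two vertices.

Apply Proposition 9 with $\kappa=t+2$, and with $s$ and $\ell$ sufficiently large. In outcome (i), use (T3). In outcome (ii), take $t$ disjoint $X$–$Z$ paths. They avoid every component of $G-Z$ that misses $X$. Give one such component with neighbourhood $Z$ to each colour.

Consider outcome (iii). Call the $d$ rail neighbours of $p$ its *leaves*. Let $Z_p$ be the set of its $h$ hub neighbours. Since $w(p)\ge\kappa$,
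$$t\le2d+h.\tag{5}$$

**Tokens.** By Menger's theorem, $X$ can be joined to the ports by $t$ disjoint paths in $C$, avoiding any two prescribed ports outside $X$. Each path meets the ports only at its end. A path ending at a hub gives that hub its colour. A path ending in an end column places a *token* of its colour on that rail, on the left or the right.

We extend the coloured subgraphs inwards from both ends. Using one new column, and advancing all other tokens along their rails, we can do any of the following:

- slide a token to an adjacent empty rail;
- merge two tokens of one colour on adjacent rails;
- absorb a token into an adjacent hub of its colour;
- emit a token from a coloured hub onto an adjacent empty rail.

We may give an uncoloured hub any colour. The number of moves needed will be bounded in terms of $|\Gamma|$ and $t$, which determines $\ell$. Since $\Gamma^\circ$ is connected, slides can move the tokens on one side onto any set of rails of the right size, if we ignore colours.

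If $Z_p\subseteq X$, choose the paths so that each end has an empty rail. Otherwise choose them to avoid some $z\in Z_p\setminus X$ and to leave an empty rail on the right. If the left end is then full, absorb the token on $p$ into a hub of $Z_p$ of its colour, giving $z$ that colour if necessary. Both sides now have an empty rail.

Call a colour *served* if it has a hub in $Z_p$. Let $f$ be the number of hubs of $Z_p$ missed by the $t$ paths. Give these hubs to distinct unserved colours for as long as possible, counting any assignment already made. Every unserved colour has at least two paths ending outside $Z_p$. So the number $u$ of colours still unserved satisfies
$$u\le\max\left(0,\frac{t-h-f}{2}\right)\le d.\tag{6}$$

Empty $p$ and use it to join all hubs of $Z_p$ of the same colour, one colour at a time. If $d=0$, there are no tokens and $Z=Z_p$, so we are done. Assume $d\ge1$.

**Case 1: $u<d$.** Whenever a side has at least $d$ tokens, fill the leaves and empty $p$. Either a leaf token is served, or two leaf tokens have the same colour. Use $p$ to absorb or merge. Continue until both sides have fewer than $d$ tokens.

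Emit one token from each coloured hub outside $Z_p$, one at a time, reducing after each emission. Finally, absorb all served tokens and merge all tokens of equal colour on the same side.

Every served colour is now connected. So is every unserved colour with a token on only one side, and we discard that token. The two sides now carry the same set of fewer than $d$ colours, each once. With $p$ and a leaf empty, the tokens can be arranged arbitrarily on the leaves. Match the two sides and join them.

**Case 2: $u=d$.** By (5) and (6), $w(p)=\kappa$ and $f=0$. So $Z_p\subseteq X$, and $X\setminus Z_p$ consists of exactly $d$ classes of size two.

In outcome (c), $d=2$ and $G-Z$ is 6-connected. Every flat vertex of $G-Z$ is adjacent to all of $Z$, since its degree in $G$ is at least $\kappa$. Apply Lemma 10 with two sets of $t$ flat vertices outside $X$. We can link the two pairs in $G-Z$ while avoiding $t$ flat vertices. Use one of these for each colour contained in $Z$.

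It remains to treat outcome (b). It suffices to connect one of the $d$ pairs, since Case 1 then applies to the others.

Emit a token from each coloured hub outside $Z_p$, each time on a side with fewer than $d$ tokens. There are now $2d$ tokens, and each side has an empty rail. Let $B$ be the block of $\Gamma^\circ$ containing $p$. It contains all the leaves, since $p$ is not a cut vertex.

If the only tokens in $B$ are on the $d$ leaves, they can be permuted arbitrarily. Take two leaves joined by a path in $B-p$ with no other leaf on it. Move one token to $p$, move the other along the path, and move the first to the vacated leaf. These transpositions generate the symmetric group, since $B-p$ is connected.

If each side has $d$ tokens, we can therefore either merge a pair or match the two sides. So assume one side has more than $d$ tokens. There are three possibilities.

1. *$B$ consists of $p$ and its leaves.* Fill the leaves and a rail $e\notin B$ adjacent to a leaf, keeping $p$ empty. Either two leaf tokens have the same colour, or one has the colour of the token on $e$. Permute the leaves if necessary and merge.

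2. *$|B|\ge d+2$ and $B$ is not a cycle.* Place at least $d+1$ tokens in $B-p$, keeping $p$ empty. Two have the same colour. By (T2), we can slide them to two leaves, ending with $p$ empty. Merge them.

3. *$B$ is a cycle of length at least four.* Then $d=2$. If exactly three tokens can be placed on $B$, two of equal colour are consecutive and can be merged. Otherwise $\Gamma^\circ=B$ and all four tokens are on this side. None of them was emitted, so every hub outside $Z_p$ is uncoloured. By (b), there is such a hub. Move the tokens around the cycle and absorb both tokens of one colour into it.

In every case all colours are connected by disjoint subgraphs. ∎
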